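\documentclass[a4paper,10pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\numberwithin{lemma}{section}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\bs}{\boldsymbol}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fd}{\mathfrak d}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}

\title[Multiscale AMP and exact Lotka--Volterra equilibria]{Multiscale Approximate Message Passing and exact equilibria of Lotka--Volterra systems beyond the stability threshold}
\author{Claude}
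\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a Lotka--Volterra system of $n$ species whose interactions are independent Gaussian variables with mean $-\mu/n$ and variance $\sigma^2/n$. For small $\sigma$, Approximate Message Passing (AMP) describes its unique uninvadable equilibrium. For $\sigma>\sqrt2$, physicists predict exponentially many uninvadable equilibria, all of them unstable.

We prove that for every $\sigma>\sqrt2$, and every $\mu$ above a finite threshold, an \emph{exact} uninvadable equilibrium can be computed in time $\exp((\log n)^{C})$ with probability tending to one. For arbitrary competitive interactions this problem is PPAD-complete. We also describe the abundance distribution of this equilibrium, by a curve shortening flow coupled to a diffusion. The coupled system has a solution if and only if $\sigma>\sqrt2$.

The algorithm is an AMP that runs on a shrinking set of undecided species and eliminates the others by exact linear algebra. A rotational form of Bolthausen's conditioning argument controls it until only polylogarithmically many equations remain.
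\end{abstract}

\maketitle

\section{Introduction}

Approximate Message Passing (AMP) algorithms are iterations driven by a large random matrix whose output can be described coordinate by coordinate \cite{Bol,BM}. In theoretical ecology they have been used to find the equilibrium of a large Lotka--Volterra (LV) system when this equilibrium is unique and stable. This article treats the opposite regime.

\subsection*{Equilibria of large Lotka--Volterra systems}
Let $A$ be an $n\times n$ matrix with independent $\cN(0,1/n)$ entries, and consider
\[
\dot x_i=x_i\big(1-x_i+(\Sigma\bs x)_i\big),\qquad \Sigma=\sigma A-\frac\mu n\bs 1\bs 1^\top .
\]
An equilibrium $\bs x^\star\ge0$ is \emph{uninvadable} if no absent species has a positive growth rate. Equivalently, it solves the linear complementarity problem
\begin{equation}\label{eq:LCP}
\bs x^\star=(\bs 1+\Sigma\bs x^\star)_+ .
\end{equation}
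Opper and Diederich \cite{OD}, Bunin \cite{Bun} and Galla \cite{Gal} predict a transition at $\sigma=\sqrt2$. Below it there should be a single solution, with a truncated Gaussian abundance distribution. Gueddari, Hachem and Najim \cite{GHN}, building on \cite{AHMN}, derive this distribution by AMP for centered elliptic matrices. For independent entries their theorem concerns $\sigma<1/\sqrt2$ (their parameter $\kappa$ is $1/\sigma$), and they solve the limiting equations for all $\sigma<\sqrt2$.

Above the transition, if the competition $\mu$ prevents unbounded growth, the dynamics is expected to fluctuate forever. Replica computations \cite{RRBBT,LR} predict that \eqref{eq:LCP} then has exponentially many solutions and that none is linearly stable. So one cannot expect the dynamics to find a solution, and there is no potential to minimize. For an arbitrary competitive matrix, \eqref{eq:LCP} amounts to finding a symmetric Nash equilibrium of a two-player game, which is PPAD-complete \cite{CDT}. To our knowledge, no subexponential algorithm was known for the random problem at any $\sigma>\sqrt2$.

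Our main result, Theorem \ref{th:main}, solves \eqref{eq:LCP} exactly in quasi-polynomial time for every $\sigma>\sqrt2$ and $\mu>\mu_0(\sigma)$. It also gives the statistics of the solution.

\subsection*{A multiscale AMP}
By homogeneity it is enough to solve
\begin{equation}\label{eq:hom}
\bs x=\bs h_+,\qquad \bs h=\sigma A\bs x+u\bs 1,\qquad \bs x\neq 0,
\end{equation}
for a suitable $u<0$. Each species is a point $(h_i,x_i)$ of the plane, and it must be brought onto the graph of $h\mapsto h_+$.

\subsubsection*{Curve shortening} We move the points as independent martingales. They slide along a smooth convex curve that sharpens into this graph by a backward curve shortening flow. This motion is just at the limit of what the constraint $\bs h=\sigma A\bs x+u\bs1$ allows. A small transverse perturbation near the corner makes it strictly feasible, and the margin absorbs all fluctuations.

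\subsubsection*{Elimination} When the remaining time is $y^2$, a species at distance much larger than $y$ from the corner has chosen its side. From then on we impose its equation exactly. The undecided species interact through a Schur complement, and the iteration continues on this smaller matrix.

\subsubsection*{The last equations} The iteration never reads a polylogarithmic number of rows of $A$. A second moment argument shows that, among quasi-polynomially many independent runs, one can be corrected to satisfy these rows as well.

\subsubsection*{About the literature} Steering coordinates along a diffusion is the idea of incremental AMP \cite{Mon,EMS}, and our initialization is a version of the root-finding phase of \cite{Sel}. Huang, Sellke and Sun \cite{HSS} characterize the algorithmic threshold of perceptron-type models by a stochastic control problem. These works describe empirical distributions at the macroscopic scale. That is not enough for \eqref{eq:LCP}, which is a square system with isolated solutions.

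The closest work on exact solutions is by Montanari and Subag \cite{MS}. They solve real random polynomial systems in polynomial time, and for bounded degrees they need of order $\sqrt{n\log n}$ more unknowns than equations. The algorithm of \cite{BVV} for random bimatrix games relies on equilibria with small support. Touboul \cite{Tou} computes the expected number of equilibria of the related neural network model.

Several tools come from elsewhere. The link between martingales and curvature flows is that of \cite{ST,KS}. Imposing constraints one after another during a random walk goes back to \cite{LM}. The use of rotational invariance follows \cite{RSF}, and the localization in Section \ref{sec:end} is in the spirit of \cite{RT}.

\subsection*{Outline of the article}
Section \ref{sec:results} states the results. Section \ref{sec:one} constructs the motion of one species. Section \ref{sec:AMP} defines and analyzes the multiscale AMP, and Section \ref{sec:end} completes the proof of Theorem \ref{th:main}. The limiting system is studied in Appendix \ref{app:sys}.

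\subsection*{Main notations and definitions}
Vectors are in bold, $\langle\bs x\rangle$ is the mean of the coordinates of $\bs x$, and $\mathcal L_n(\bs x)$ is their empirical law. We write $\mathcal L(X)$ for the law of $X$, $\mathcal W_2$ for the Wasserstein distance and $s_{\min}$ for the least singular value. Primes on functions of $(t,h)$ are derivatives in $h$. Positive constants $c,C$ depend only on $\sigma$. ``With high probability'' (w.h.p.) means with probability $1-o(1)$.

Algorithms use real arithmetic and may draw uniform and Gaussian variables. Spectral decompositions are counted at polynomial cost. We use the following bound from \cite{SST}: if $\Gamma$ is a $d\times d$ matrix with independent $\cN(0,1)$ entries and $M$ is deterministic, then
\begin{equation}\label{eq:SST}
\PP\big(s_{\min}(M+\Gamma)\le t\big)\le 2.35\,t\sqrt d .
\end{equation}

\section{Equilibria beyond the threshold}\label{sec:results}

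\subsection{The limiting system}
Let $\Lambda:[0,1]\to[0,\sigma^2]$ be continuous, $q>0$ and $u\in\RR$. Define a function $f$ and a diffusion $h_t$ by
\begin{gather}
\partial_tf+\frac12\,\frac{f''}{1+\Lambda(t)f'^2}=0,\qquad f(1,h)=h_+,\label{eq:PDE}\\
dh_t=\frac{dW_t}{\sqrt{1+\Lambda(t)p_t^2}},\qquad p_t=f'(t,h_t),\qquad h_0\sim\cN(u,q).\label{eq:SDE}
\end{gather}
Read backward in time, \eqref{eq:PDE} is the curve shortening flow of the graph of $f$ in the metric $dh^2+\Lambda\,dx^2$. The process $f(t,h_t)$ is a martingale that ends at $(h_1)_+$. The triple $(\Lambda,q,u)$ is required to satisfy
\begin{subequations}\label{eq:sys}
\begin{align}
\sigma^2\,\EE f(0,h_0)^2&=q,\label{eq:sysa}\\
\sigma^2\,\EE\, p_0^2&=1,\label{eq:sysb}\\
\sigma^2\,\EE\frac{p_t^2}{1+\Lambda(t)p_t^2}&=1\qquad(0\le t<1).\label{eq:sysc}
\end{align}
\end{subequations}

\begin{lemma}\label{lem:sys}
System \eqref{eq:sys} has a solution if and only if $\sigma>\sqrt2$. In that case the set of solutions is compact, and every solution satisfies $u<0$, $\Lambda(1)>0$ and $\PP(h_1>0)=(1+\Lambda(1))/\sigma^2$. The number
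\[
\mu_0(\sigma)=\max_{\text{solutions}}\ \frac{-u}{\EE(h_1)_+}
\]
is finite, and it tends to $0$ as $\sigma\downarrow\sqrt2$.
\end{lemma}

The proof is in Appendix \ref{app:sys}.

\subsection{Main result}

\begin{theorem}\label{th:main}
Let $\sigma>\sqrt2$ and $\mu>\mu_0(\sigma)$. There is a randomized algorithm with running time $\exp((\log n)^{C})$ which, given $\Sigma$, returns w.h.p.\ an exact solution $\bs x^\star$ of \eqref{eq:LCP}.

Moreover, for each $n$ there is a deterministic solution of \eqref{eq:sys} such that, in probability,
\[
\mathcal W_2\Big(\mathcal L_n(\bs x^\star),\ \mathcal L\Big(\frac{(h_1)_+}{u+\mu\,\EE(h_1)_+}\Big)\Big)\to0,
\qquad
\frac{\#\{i:x_i^\star>0\}}n-\frac{1+\Lambda(1)}{\sigma^2}\to0 .
\]
\end{theorem}

The proof solves \eqref{eq:hom}, which does not involve $\mu$. Normalizing the solution to a probability vector gives the following statement for the random replicator model of \cite{OD}.

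\begin{corollary}
For every $\sigma>\sqrt2$, an exact symmetric Nash equilibrium of the symmetric game with payoff matrix $\sigma A-I$ can be computed w.h.p.\ in time $\exp((\log n)^C)$.
\end{corollary}

\begin{remark}
The equilibrium has more than $n/\sigma^2$ surviving species. It therefore lies beyond May's stability bound, as predicted in \cite{RRBBT}. Since $\mu_0(\sigma)\to0$ at the threshold, the theorem applies on an interval of values $\sigma>\sqrt2$ for every fixed $\mu>0$.
\end{remark}

\begin{remark}
We do not prove that $\mu_0$ is optimal, that \eqref{eq:sys} has a unique solution, or that $\bs x^\star$ is typical among the equilibria. Polynomial time and correlated (elliptic) entries are left open.
\end{remark}

\subsection{One pass of the algorithm}
From now on $\sigma>\sqrt2$. We fix
\[
L=(\log n)^{10},\qquad \eps=L^{-K_1},\qquad N=\lceil\eps^{-K_2}\rceil,\qquad T=N^2,\qquad k=N^{K_3},
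\]
where the integers $K_1,K_2,K_3$ are chosen large, in this order. The notation $\tO(\cdot)$ hides a power of $N$ whose exponent does not depend on $K_3$.

The algorithm uses a slightly subcritical version of \eqref{eq:sys}.

\begin{lemma}\label{lem:approx}
For large $n$ there is a triple $(\Lambda,q,u)$, at distance $o(1)$ from the solutions of \eqref{eq:sys}, for which \eqref{eq:sysa} holds, $1-\sigma^2\EE p_0^2\in[\eps^2/2,2\eps^2]$, and \eqref{eq:sysc} holds up to $2\eps^2$. We have $q,-u\in[c,C]$, $\EE p_t^2\ge c$, and $\Lambda\ge c$ on $[3/4,1]$. With $\tau=1-t$, we also have $|\dot\Lambda|\le C/\tau$ and
\begin{equation}\label{eq:fest}
\begin{gathered}
0<f'<1,\qquad |\partial_h^rf|\le C_r\tau^{(1-r)/2}\quad(r\ge1),\qquad 0\le f-h_+\le\sqrt\tau\, e^{-h^2/2\tau},\\
f''\ge c_R\,\tau^{-1/2}\quad\text{for }|h|\le R\sqrt\tau .
\end{gathered}
\end{equation}
\end{lemma}

This lemma is also proved in Appendix \ref{app:sys}. We fix such a triple, and two disjoint sets $F,H\subset[n]$ of size $k$.

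\begin{proposition}\label{prop:pass}
There is a randomized procedure, called a \emph{pass}, that does not read the rows of $A$ indexed by $F\cup H$ and w.h.p.\ returns a vector $\bs x\ge0$, with support $S\supset F\cup H$, having the following properties. Put $\bs h=\sigma A\bs x+u\bs1$ and $S_0=S\setminus(F\cup H)$.
\begin{enumerate}[label=(\roman*)]
\item $|x_i-h_i|\le e^{-L/2}$ on $S_0$, $\ n^{-C}\le x_i\le 2L$ on $S$, and $h_i\le-n^{-C}$ outside $S$.
\item $\mathcal W_2\big(\mathcal L_n(\bs x),\mathcal L((h_1)_+)\big)$ and $\big||S|/n-\PP(h_1>0)\big|$ are at most $1/\log n$, for $h_1$ given by \eqref{eq:SDE}.
\item The rectangular matrix $(I-\sigma A)_{S_0,S}$ satisfies $s_{\min}\ge n^{-3}$.
\item $\bs x\cdot\bs\omega\ge c\eps^2n$ and $\|\bs\omega\|\le\sqrt n$. Here $\bs\omega$ is part of the internal randomness of the pass. It is independent of $A$ and has independent entries, each equal to an $\cN(0,3/4)$ variable with probability $\eps^2$ and to $0$ otherwise.
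\end{enumerate}
\end{proposition}

Proposition \ref{prop:pass} is proved in Sections \ref{sec:one} and \ref{sec:AMP}.

\section{The motion of one species}\label{sec:one}

No matrix appears in this section.

\subsection{A perturbed diffusion}
Let $y_j=2^{-j}$ and $t_j=1-y_j^2$. \emph{Epoch} $j$ is the interval $[t_j,t_{j+1}]$. Let $J=\lceil C\log n\rceil$ with $C$ large. Fix a small constant $b>0$ and a smooth function $\chi$ with $\mathbf 1_{[-1,1]}\le\chi\le\mathbf 1_{[-2,2]}$. We define a continuous planar martingale
\begin{equation}\label{eq:xh}
dh=\sqrt a\,dW^1,\qquad dx=p\sqrt a\,dW^1+\nu\,dW^2,\qquad h_0\sim\cN(u,q),
\end{equation}
where $W^1,W^2$ are independent Brownian motions.

In each epoch the species is plain, perturbed or relaxing. It is relaxing in epoch $j$ if it was perturbed in epoch $j-1$. Otherwise, for $j<J$, an independent coin makes it perturbed with probability $\eps$. In all other cases it is plain.

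\begin{itemize}
\item[-] \emph{Plain.} Here $a=(1+\Lambda f'^2)^{-1}$ and $x=f(t,h)$. So $p=f'$ and $\nu=0$.
\item[-] \emph{Perturbed.} The coefficient $a$ is the same, and $x=f(t,h)+b\,y_jM_t\,\psi(t,h)$, where
\[
\psi(t,h)=\EE\big[\chi(h_{t_{j+1}}/y_{j+1})\mid h_t=h\big],\qquad
M_t=e^{-(t_{j+1}-t)/2y_j^2}\sin\frac{W^2_t-W^2_{t_j}}{y_j}.
\]
The processes $M_t$ and $\psi(t,h_t)$ are independent martingales. We get $p=f'+by_jM\psi'$ and $\nu=b\psi\widetilde M$, where $\widetilde M$ is $M$ with the sine replaced by a cosine. Note that $\EE M_t=0$ and $\EE\widetilde M_t=e^{-3/8}$.
\item[-] \emph{Relaxing.} With $M$ the final value from the previous epoch,
\[
x=\tilde f(t,h):=f(t,h)+b\,y_{j-1}M\,\frac{t_{j+1}-t}{t_{j+1}-t_j}\,\chi(h/y_j),\qquad a=-2\,\partial_t\tilde f/\tilde f'' .
\]
So $p=\tilde f'$ and $\nu=0$. By \eqref{eq:fest}, $a$ and $p$ differ from their plain values by $O(b)\mathbf 1_{|h|\le2y_j}$.
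\end{itemize}

For small $b$ we have $a\in[c,2]$ and $|p|,|\nu|\le2$. Within an epoch the coefficients are Lipschitz in $(t/y_j^2,h/y_j,W^2/y_j)$. We have $x_1=(h_1)_+$, and the process coincides with that of \eqref{eq:SDE} with probability $1-O(\eps\log n)$.

Over one epoch the derivative of the flow of \eqref{eq:SDE} has a bounded second moment. The Cauchy--Schwarz inequality therefore gives
\begin{equation}\label{eq:psi}
\psi+y_j^2\psi'^2\le C\,\PP\big(|h_{t_{j+1}}|\le y_j\mid h_t=h\big).
\end{equation}

\subsection{The population near the corner}
Any martingale $h$ with variance rate $a\in[a_0,2]$ has the following two properties, with constants depending on $a_0$.
\begin{enumerate}[label=(M\arabic*)]
\item $\PP(|h_t-y|\le r)\le Cr^c$ for all $t\ge1/2$, $y\in\RR$ and $r>0$.
\item If $|h_{t'}|,|y|\le Rr$ and $r^2/R\le t-t'\le Rr^2$, then $|h_t-y|\le r$ with conditional probability at least $c_R$.
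\end{enumerate}
Both follow from It\^o's formula in the running time $\theta\le t$. For (M1), $s^{-a_0/4}e^{-(h_\theta-y)^2/4s}$ with $s=r^2+t-\theta$ is a supermartingale. For (M2), $s^{-K}(1-(h_\theta-y)^2/s)_+^3$ with $s=r^2+8R^3(t-\theta)$ is a submartingale when $K$ is large.

Put $\pi_j=\PP(|h_{t_j}|\le y_j)$. Then $\pi_0\ge c$, and $\pi_{j+1}\ge c\pi_j$ by (M2).

\begin{lemma}\label{lem:doubling}
For $t\ge t_j$ and $R\ge1$, we have $\PP(|h_t|\le Ry_j)\le CR^C\pi_j$.
\end{lemma}

\begin{proof}
Since $\pi_{j+1}\ge c\pi_j$, it suffices to show that $\sup_{t\ge t_j}\PP(|h_t|\le y_j)\le K\pi_j$ for all $j$. This holds for $j=0$ if $K$ is large, and we proceed by induction. The increments of $h$ after $t_{j-1}$ are sub-Gaussian at scale $y_j$, so for $\ell\ge1$
\[
\PP(|h_t|\le y_j)\le\PP(|h_{t_{j-1}}|\le2^\ell y_j)+\sum_{r>\ell}2e^{-c4^r}\,\PP(|h_{t_{j-1}}|\le2^ry_j).
\]
The first term is at most $C_\ell\pi_j$ by (M2). The probability in the sum is at most $KC^r\pi_j$: use the induction hypothesis if $r\le j$, and $\pi_j\ge c^{j+1}$ if $r>j$. Choose $\ell$ with $\sum_{r>\ell}2e^{-c4^r}C^r\le1/2$, and then $K\ge2C_\ell$.
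\end{proof}

Let $j_0$ be the first index with $y_{j_0}\le L^{-2}$. The species \emph{settles} at the first $t_j$ with $j\ge j_0$ and $|h_{t_j}|>Ly_j$. It settles as \emph{present} if $h_{t_j}>0$ and as \emph{absent} otherwise. It is \emph{active} in epoch $j$ if it has not settled by time $t_j$. Let $\fm_j$ be the probability of being active, $\fd_j$ the probability of having settled as present, and $\PP_j,\EE_j$ the conditional law and expectation given that it is active.

Outside an event of probability $e^{-cL^2}$, we have $|h_t-h_{t_j}|\le Ly_j/4$ for all $j\le J$ and $t\ge t_j$. Since $\pi_j\ge n^{-C}$, this event is negligible in all the estimates below. In particular, a species with $|h_t|\le Ly_j/2$ at some $t\ge t_j$ is active in epoch $j$. For $t$ in epoch $j\le J$,
\begin{equation}\label{eq:pop}
\fm_j\le L^C\pi_j,\qquad \PP_j\big(f'(t,h_t)\ge c\big)\ge c,\qquad \PP_j(\text{not plain})\le2\eps .
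\end{equation}
The first bound follows from Lemma \ref{lem:doubling} if $j\ge j_0$, and from $\pi_j\ge c^{j+1}$ otherwise. The third holds because the coins tossed at $t_{j-1}$ and $t_j$ do not affect $h$ before $t_j$.

For $j<j_0$ the second bound follows from $\EE p_t^2\ge c$. For $j\ge j_0$, choose $i$ with $y_i\le Ly_j<2y_i$. Then $\fm_j\le C\pi_i$ by Lemma \ref{lem:doubling}. By (M2), $h_t\in[y_i/4,y_i/2]$ with probability at least $c\pi_i$. On this event the species is active and $f'\ge1/2$.

Finally, (M1) gives $\fm_{j_0}=o(1)$ and $\fm_J\le n^{-2}$.

\subsection{The gain from the perturbation}
The matrix will supply a planar Brownian motion to each active species. We shall see that it can produce the motion \eqref{eq:xh} provided this motion is sufficiently correlated with that noise. The next proposition gives the required correlation, with a margin.

For $t$ in epoch $j<J$, put $e_x=\EE_j[ap^2+\nu^2]$ and $e_h=\EE_j\,a$. By \eqref{eq:pop}, both lie in $[c,C]$.

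\begin{proposition}\label{prop:gain}
The equation
\begin{equation}\label{eq:lambda}
\sigma^2\Big(\frac{\fd_j}{1+\lambda^2}+\frac{\fm_j\,e_x}{\lambda^2e_x+e_h}\Big)=1
\end{equation}
has a solution $\lambda=\lambda(t)\in[c\sqrt\eps,C]$, and $\lambda\ge c$ if $j\ge1$. Put
\[
e=\lambda^2e_x+e_h,\qquad\alpha=e_h/e,\qquad\beta=1-\alpha=\lambda^2e_x/e .
\]
One can write $d(W^1,W^2)=O_t\,d(\omega^x,\omega^h)$, where $\omega$ is a planar Brownian motion and $O_t$ is an orthogonal matrix depending on $t$ and on the state of the species, so that
\[
\lambda\,\EE_j\frac{d[x,\omega^x]}{dt}\ge(\beta+2\eps^2)\sqrt e,\qquad
\EE_j\frac{d[h,\omega^h]}{dt}\ge(\alpha+2\eps^2)\sqrt e,\qquad
\EE_j\frac{d[x,\omega^h]}{dt}\ge c .
\]
\end{proposition}

\begin{proof}
Put $\eps_1=\eps\log n$.

\emph{Step 1: $\lambda^2=\Lambda+O(\eps_1)$.} Suppose $j=0$. Then \eqref{eq:lambda} reads $\lambda^2=\sigma^2-e_h/e_x$. Without perturbation we would have $e_x=\sigma^{-2}+O(\eps^2)$ and $e_h=1-\Lambda e_x$, hence $\lambda^2=\Lambda+O(\eps^2)$. The perturbation leaves $e_h$ unchanged. Since $\EE M_t=0$, it increases $e_x$ by an amount of exact order $\eps$. So $c\eps\le\lambda^2-\Lambda\le C\eps$.

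Suppose $j\ge1$. By \eqref{eq:pop}, $\Lambda e_x+e_h=1+O(\eps)$. Up to negligible terms, $ap^2+\nu^2$ equals $1/(1+\Lambda)$ for a species settled as present and $0$ for one settled as absent. So at $\lambda^2=\Lambda$ the left side of \eqref{eq:lambda} is $\sigma^2\EE[ap^2+\nu^2]+O(\eps)=1+O(\eps_1)$. Its derivative in $\lambda^2$ is at most $-c$, and $\Lambda\ge c$. The claim follows.

\emph{Step 2: the total correlation.} Define $\theta\in(-\pi/2,\pi/2)$ and the speed $\varsigma$ by $\tan\theta=\lambda p$ and $\varsigma^2=a(1+\lambda^2p^2)$. Let $\mathsf t=(\sin\theta,\cos\theta)^\top$ and $\mathsf n=(\cos\theta,-\sin\theta)^\top$. First take $dW^1=\mathsf t\cdot d\omega$ and $dW^2=\mathsf n\cdot d\omega$. Then $(\lambda\,dx,dh)^\top=\mathsf S\,d\omega$ with
\[
\mathsf S=\varsigma\,\mathsf t\mathsf t^\top+\lambda\nu\,(1,0)^\top\mathsf n^\top,\qquad
\tr\mathsf S=\varsigma+\lambda\nu\cos\theta,\qquad e=\EE_j[\varsigma^2+\lambda^2\nu^2].
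\]
Using $z^2\ge2z-1$, we obtain
\begin{equation}\label{eq:gain}
(\EE_j\tr\mathsf S)^2-e\ \ge\ \EE_j\big[2\lambda\nu\cos\theta-\lambda^2\nu^2-(\varsigma-1)^2\big].
\end{equation}
The first term on the right is linear in $b$, while the losses are quadratic in $b$.

Indeed, (M2), \eqref{eq:psi} and Lemma \ref{lem:doubling} give
\[
c\eps\pi_j\le\EE[\psi;\ \text{perturbed}]\le\EE[\psi+y_j^2\psi'^2;\ \text{perturbed}]\le C\eps\pi_j .
\]
For a perturbed species, $\cos\theta$ is within $O(b)$ of $(1+\lambda^2f'^2)^{-1/2}$, and $\widetilde M$ is independent of $h$. Hence $\EE[\nu\cos\theta]\ge cb\eps\pi_j$ and $\EE\nu^2\le Cb^2\eps\pi_j$. Next,
\[
|\varsigma-1|\le C\eps_1+Cb\lambda^2y_j|\psi'|\,\mathbf 1_{\text{perturbed}}+Cb\,\mathbf 1_{\text{relaxing},\ |h|\le2y_j}.
\]
The last event occurs only for $j\ge1$, where $\lambda\ge c$. It has probability at most $C\eps\pi_j$. To see this, decompose over dyadic values of $|h_{t_j}|$, which is independent of the relevant coin, and use Lemma \ref{lem:doubling} with the sub-Gaussian tail of $h_t-h_{t_j}$.

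The constants that multiply powers of $b$ here do not depend on $b$. For $b$ small and $K_1$ large, the right side of \eqref{eq:gain} is therefore at least
\[
(cb-Cb^2)\lambda\eps\,\pi_j/\fm_j-C\eps_1^2\ \ge\ \eps^{3/2}L^{-C}.
\]
Since $e=1+O(\eps_1)$, we get $\EE_j\tr\mathsf S\ge\sqrt e+\eps^{3/2}L^{-C}$.

\emph{Step 3: splitting it between the coordinates.} By \eqref{eq:pop} and $|\sin\theta|\le C\lambda$,
\[
\EE_j\mathsf S_{xx}=\beta\sqrt e+O(\lambda\eps_1),\qquad \EE_j\mathsf S_{xh}\ge c\lambda,\qquad \EE_j[\mathsf S_{xh}-\mathsf S_{hx}]=O(\eps).
\]
Rotate $d\omega$ by a deterministic angle $\varphi$. Then $\mathsf S_{xx}$ becomes $\mathsf S_{xx}\cos\varphi+\mathsf S_{xh}\sin\varphi$, and some $\varphi=O(\eps_1)$ makes its mean equal to $(\beta+2\eps^2)\sqrt e$. The trace becomes $\tr\mathsf S\cos\varphi+(\mathsf S_{xh}-\mathsf S_{hx})\sin\varphi$, so its mean changes by only $O(\eps_1^2)$. This gives the first two inequalities. The bound $\EE_j\mathsf S_{xh}\ge c\lambda$ persists and gives the third.
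\end{proof}

We now lower these correlations to prescribed values. Give the species a uniform label $U\in[0,1]$ and two independent planar Brownian motions, called \emph{common} and \emph{private}. For $\bullet\in\{x,h\}$, let $d\omega^\bullet$ be the common increment if $U\le\kappa_\bullet(t)$ and the private increment otherwise. The law of $(x,h)$ is unchanged and independent of $U$.

By Proposition \ref{prop:gain} we can choose $\kappa_x\le1$ and $\kappa_h\le1-\eps^2$ so that the mean covariation rates $o_x,o_h$ of $x,h$ with the corresponding common coordinates satisfy
\[
\lambda^2o_x^2=(\beta^2+\eps^2\alpha\beta)e,\qquad o_h^2=(\alpha^2+\eps^2\alpha\beta)e .
\]
Equivalently,
\begin{equation}\label{eq:design}
\lambda^2(e_x-o_x^2)=e_h-o_h^2=(1-\eps^2)\alpha\beta e .
\end{equation}
Note that $\alpha\ge c$ and $\beta\asymp\lambda^2$. On a subinterval of epoch $j$ of length $O(y_j^2/N)$, the rates $e_x,e_h$ vary by $O(N^{-1/2})$. Hence $\lambda,\alpha,\beta,e,o_x,o_h$ vary there by factors $1+O(\eps^{-C}N^{-1/2})$.

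\section{Proof of Proposition \ref{prop:pass}: the multiscale AMP}\label{sec:AMP}

\subsection{Description of a pass}

\subsubsection*{Index sets}
Set aside a list $R$ of $\lceil n^{0.7}\rceil$ species outside $F\cup H$, and a list $R'$ of $\lceil n^{0.9}\rceil$ new row indices. They will absorb small errors. The species outside $F\cup H\cup R$ are \emph{ordinary}. Let $G$ be the matrix with columns $[n]\setminus H$ and rows $([n]\setminus H)\cup R'$, whose rows in $F\cup R'$ are freshly sampled and whose other rows are taken from $A$. Its entries are independent $\cN(0,1/n)$ variables.

Each ordinary species will follow a copy of the process of Section \ref{sec:one}. The set $[n]\setminus H$ is partitioned into $B$ (undecided), $D$ (present) and $Z$ (absent), with $D=Z=\emptyset$ at first. At each $t_j$ with $j_0\le j\le J$, the ordinary species that settle move to $D$ or $Z$. Then $R$ and $R'$ are cut to their first $\lceil\bar m^{0.7}\rceil$ and $\lceil\bar m^{0.9}\rceil$ entries, where $\bar m$ is $k$ plus the number of active ordinary species. The species cut from $R$ move to $D$.

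Thus $B$ consists of $F$, $R$ and the active ordinary species. Write $m=|B|\ge k$ and $d=|D|$.

The pass maintains a list $\mathcal X$ of vectors indexed by columns and a list $\mathcal Y$ of vectors indexed by rows, always restricted to the current $B$ and $B\cup R'$. Let $P$ be the orthogonal projection of $\RR^B\times\RR^{B\cup R'}$ onto $\operatorname{span}\mathcal X\times\operatorname{span}\mathcal Y$. The number of steps and the total length of the lists will be at most $T$.

\subsubsection*{Initialization}
Let $f_0=f(0,\cdot)$ and, for independent standard Gaussians $\xi,\xi'$,
\[
\Psi(z)=\sigma^2\,\EE\Big(\EE\big[f_0(u+\sqrt z\,\xi+\sqrt{q-z}\,\xi')\mid\xi\big]\Big)^2 .
\]
Then $\Psi(0)\ge c$ and $\Psi(q)=q$. Gaussian integration by parts gives $\sigma^2(\EE p_0)^2\le\Psi'\le\sigma^2\EE p_0^2$, so $c\le\Psi'\le1-\eps^2/2$. The sequence $z_0=0$, $z_l=\Psi(z_{l-1})$ therefore increases geometrically to $q$.

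Put $\varrho_l=\sqrt{z_l-z_{l-1}}$ and write $h_0=u+\sum_l\varrho_l\zeta_l$ with independent standard Gaussians $\zeta_l$. The conditional expectation of $\sigma f_0(h_0)$ given $\zeta_1,\dots,\zeta_l$ has second moment $z_{l+1}$. Its martingale expansion is thus
\[
\sigma f_0(h_0)=\sum_{l\ge1}\varrho_l\,v_l,
\]
where the $v_l=v_l(\zeta_1,\dots,\zeta_{l-1})$ are orthonormal, $v_1=1$ and $|v_{l+1}|\le C(1+|\zeta_l|)$.

For $l\le\lceil\eps^{-3}\rceil$, define $\bs v_l$ by applying $v_l$ to $\bs\zeta_1,\dots,\bs\zeta_{l-1}$ at each ordinary species. On $R\cup F$, its entries are fresh standard Gaussians, shifted by $\sigma L/\varrho_1$ when $l=1$. Put $\bs\zeta_l=\sqrt n\,G\bar{\bs v}_l$, where $\bar{\bs v}_1,\bar{\bs v}_2,\dots$ is the Gram--Schmidt sequence of the $\bs v_l$. Add $\bs v_l$ to $\mathcal X$ and $\bs\zeta_l$ to $\mathcal Y$.

Each $\bar{\bs v}_l$ is determined by the past and orthogonal to its predecessors, so the $\bs\zeta_l$ are independent standard Gaussian vectors. Each ordinary species $i$ completes its sequence with fresh Gaussians and obtains its starting point $h_{0,i}$. The starting vector is $\bs x^0=\sigma^{-1}\sum_l\varrho_l\bs v_l$. W.h.p., $x_i^0=f_0(h_{0,i})+O(e^{-L})$ for ordinary $i$, and $x^0_i=L+O(\log n)$ on $R\cup F$.

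The species of $H$ will have abundance $1$. The initial field on the rows outside $F\cup H$ is therefore $\bs h^0=\sigma G\bs x^0+u\bs1+\sigma A_{\cdot,H}\bs 1$. Define a residual $\bs r$ by $r_i=h_{0,i}-h_i^0$ for ordinary $i$, by $r_i=x_i^0-h_i^0$ on $R$, and by $r_i=0$ on $F\cup R'$. W.h.p., $\bs v_l\cdot\bs v_{l'}/n=\mathbf 1_{l=l'}+\tO(n^{-0.3})$, so $\|G\bs v_l-\bs\zeta_l\|_\infty=\tO(n^{-0.3})$. Consequently
\begin{equation}\label{eq:res}
\|\bs r\|_1=\tO(n^{0.7}),\qquad\|\bs r\|_\infty=O(L).
\end{equation}

\subsubsection*{The nonlinear step}
Cut each epoch $j<J$ into $2\lceil3NL\rceil$ intervals whose lengths first increase and then decrease geometrically, with ratio $1+1/N$. The largest length is of order $y_j^2/N$, and the first and last are at most $e^{-2L}$. At the start of the epoch, each species of $F$ draws a fictitious state from $\PP_j$. It then behaves like an active ordinary species.

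Consider an interval of length $s^2$, and let bars denote time averages over it. Its input is a standard Gaussian vector $\bs\zeta=(\bs\zeta^x,\bs\zeta^h)\in\RR^B\times\RR^{B\cup R'}$, which is freshly sampled for the first interval of an epoch. The \emph{incoming message} is
\begin{equation}\label{eq:g}
\bs g^\bullet=s\,\bar o_\bullet\,(\bs\zeta-P\bs\zeta)^\bullet,\qquad\bullet\in\{x,h\}.
\end{equation}
Add $\bs\zeta^x$ to $\mathcal X$ and $\bs\zeta^h$ to $\mathcal Y$. Each $i\in B\setminus R$ runs \eqref{eq:xh} over the interval. Its common Brownian motion has increment $s(\zeta_i^x,\zeta_i^h)$ and is filled in by an independent bridge. Let $\Delta_i$ be the resulting increment of $(x,h)$. With fresh standard Gaussians $\xi_i$, the \emph{outgoing message} $\bs v=(\bs v^x,\bs v^h)$ is
\begin{equation}\label{eq:v}
\begin{aligned}
&v_i=\Delta_i-g_i&&(i\in B\setminus R),\\
&v_i^x=s(\xi_i+c_i),\qquad v_i^h=v_i^x+g_i^x-g_i^h&&(i\in R),\\
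&v_i^h=s(\xi_i+c_i')&&(i\in R').
\end{aligned}
\end{equation}
Once, in a longest interval of epoch $0$, we also add $\bs r$ to $\bs v^h$. The corrections $\bs c$ and then $\bs c'$ are the vectors of least norm for which $P\bs v=0$.

\subsubsection*{The linear step}
Suppose the interval is not the last of its epoch. For $\bs\delta\in\RR^{B\cup D}$, extended by zero on $Z$, put $\iota(\bs\delta)=(\bs\delta_B,(\sigma G\bs\delta)_{B\cup R'})$, and let
\[
V=\{\bs\delta:\ (\sigma G\bs\delta)_D=\bs\delta_D,\ \ P\iota(\bs\delta)=0\}.
\]
First draw two radii $\rho_x,\rho_h$ with the law that $\|\bs g^x\|,\|\bs g^h\|$ must have in \eqref{eq:g} for the next interval. These are independent scaled chi variables. We look for $\bs\delta\in V$ such that
\begin{equation}\label{eq:step}
\iota(\bs\delta)=\bs v+\bs g_+,\qquad \bs g_+^\bullet\perp\bs v^\bullet,\qquad\|\bs g_+^\bullet\|=\rho_\bullet\qquad(\bullet\in\{x,h\}).
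\end{equation}
These are four scalar equations.

For $\alpha'\in(0,1)$ and $\beta'=1-\alpha'$, define $\hat\lambda=\hat\lambda(\alpha')>0$ and $w(\alpha')$ by
\begin{equation}\label{eq:w}
\sigma^2\Big(\frac{d/n}{1+\hat\lambda^2}+\frac mn\,\frac{\beta'}{\hat\lambda^2}\Big)=1,\qquad w(\alpha')=\Big(\frac{\hat\lambda\alpha'}{\beta'}\Big)^2 .
\end{equation}
Take $\alpha,\beta,e$ at the current time and $w=w(\alpha)$. Give $V$ the Euclidean norm $\|\bs\delta\|_w^2=w\|\iota(\bs\delta)^x\|^2+\|\iota(\bs\delta)^h\|^2$. The rule has three stages.

\begin{enumerate}[label=(\alph*)]
\item Let $\ell_i\in V$ represent the functional $\bs\delta\mapsto(\sigma G\bs\delta)_i$. By semidefinite programming, find an operator $0\preceq Q\preceq I$ on $V$ with $\tr(I-Q)\le3T$ and $\langle\ell_i,Q\ell_i\rangle_w\le\log^6n$ for all $i\in D\cup Z$. Let $V'$ be its spectral subspace for $[1/2,1]$. Then $V'$ has codimension at most $6T$, and the restrictions of these functionals to $V'$ have squared norm at most $2\log^6n$.
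\item Diagonalize the form $w\|\bs\delta_B\|^2$ on $V'$. This gives an orthonormal basis $(\bs\delta^l)$ with $\iota(\bs\delta^l)=(w^{-1/2}\cos\theta_l\,\bs e^x_l,\ \sin\theta_l\,\bs e^h_l)$, where $(\bs e_l^x)$ and $(\bs e_l^h)$ are orthonormal families.
\item Put $\phi_l^\bullet=\sqrt m\ \bs e_l^\bullet\cdot\bs v^\bullet/\|\bs v^\bullet\|$ and $\varkappa=s\sqrt{\alpha e/\beta}$, and draw standard Gaussians $\xi_l$. Solve \eqref{eq:step} for $(a_1,\dots,a_4)$ in
\[
\bs\delta=\varkappa\sum_l\Big(a_1\cos\theta_l\,\phi_l^x+a_2\sin\theta_l\,\phi_l^h+a_3\xi_l\mathbf 1_{\cos^2\theta_l>\alpha}+a_4\xi_l\mathbf 1_{\cos^2\theta_l\le\alpha}\Big)\bs\delta^l .
\]
Take the solution nearest to $a^*=(\sqrt{1-\eps^2},\sqrt{1-\eps^2},\eps,\eps)$.
\end{enumerate}
If a stage fails, put $\bs\delta=0$ and draw $\bs g_+$ uniformly among the vectors in $\ker P$ that satisfy the last two conditions of \eqref{eq:step}. In all cases, add $\bs v^x/s$ to $\mathcal X$ and $\bs v^h/s$ to $\mathcal Y$. The vector $\bs g_+$ is the next incoming message. The next $\bs\zeta$ is obtained from it through \eqref{eq:g}, with $P\bs\zeta$ a fresh standard Gaussian vector in the range of $P$.

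Let $\mathcal G$ be the group of pairs $(O,O')$ of orthogonal maps of $\RR^B$ and $\RR^{B\cup R'}$ that fix every vector of $\mathcal X$ and $\mathcal Y$ respectively. It acts by $G\mapsto O'GO^\top$ and $\bs\delta\mapsto O\bs\delta$. This action does not change the \emph{outer values} $(\sigma G\bs\delta)_{D\cup Z}$. Stages (a) and (b) do not use $\bs v$. We make them equivariant in law by applying an independent uniform element of $\mathcal G$ before them and undoing it afterwards.

\subsubsection*{Output}
The pass returns $\bs x^0+\sum\bs\delta$, with the entries in the final set $Z$ replaced by $0$, and with entries $1$ on $H$.

\subsection{A rotational form of Bolthausen's conditioning argument}
At any moment, let $\cF$ be generated by the visible entries of $A_{\cdot,H}\bs1$, the vectors $\bs\zeta$, and all randomness used so far in the initialization and the nonlinear steps. The index sets, the lists and the messages are $\cF$-measurable.

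\begin{lemma}\label{lem:cond}
\begin{enumerate}[label=(\roman*)]
\item Given the preceding $\cF$, each new $\bs\zeta$ is a standard Gaussian vector.
\item Given $\cF$ and all past outer values, the law of $G$ is $\mathcal G$-invariant.
\item Given $\cF$, one can couple $G$ with a matrix $\widetilde G$ of independent $\cN(0,1/n)$ entries so that $\rank(G-\widetilde G)\le2T$.
\end{enumerate}
\end{lemma}

\begin{proof}
After the initialization, $G$ is a Gaussian matrix conditioned on the products $G\bar{\bs v}_l$. So (ii) holds, and (iii) holds with rank at most $\lceil\eps^{-3}\rceil$. A nonlinear step adds only independent randomness. Shrinking the index sets replaces $\mathcal G$ by a subgroup.

Consider a linear step, and condition also on the radii. Let $\mathcal G'\subset\mathcal G$ be the stabilizer of $\bs v$. By equivariance, the conditional joint law of $G$, $\bs g_+$ and the new outer values is $\mathcal G'$-invariant. The group $\mathcal G'$ acts transitively on the product of two spheres in which $\bs g_+$ lies. Hence $\bs g_+$ is uniform on this product, which gives (i). Conditioning on $\bs g_+$ and on the outer values preserves invariance under the stabilizer of $\bs g_+$, which gives (ii).

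For (iii), let $\bs g'$ be an independent uniform point of the same product. Let $(O,O')\in\mathcal G'$ be the pair of reflections that sends $\bs g_+$ to $\bs g'$. Given $\cF$, $\bs g_+$ and $\bs g'$, the matrix $O'GO^\top$ has the law that $G$ has given $\cF$ and the event that the message equals $\bs g'$. Averaging over $\bs g'$ returns the conditional law of $G$ before the step. Moreover $\rank(O'GO^\top-G)\le2$. Composing these couplings over all steps proves (iii).
\end{proof}

By (i), the ordinary species follow \emph{exactly} independent copies of the process of Section \ref{sec:one}. For the analysis we continue these copies with fresh noise after they settle. In particular, w.h.p., $m/n-\fm_j$ and $d/n-\fd_j$ are $O(n^{-0.3})$ in every epoch. Comparing \eqref{eq:lambda} with \eqref{eq:w}, we get
\begin{equation}\label{eq:lhat}
\hat\lambda(\alpha)=\lambda\,\big(1+\tO(n^{-0.3})\big).
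\end{equation}
For $j\ge j_0$ we also get $\sigma^2d/n=1+\lambda^2+o(1)\ge1+c$.

\subsection{Size of the messages}

\begin{lemma}\label{lem:mess}
W.h.p., at every step, the entries of $P\bs\zeta$, $\bs c$ and $\bs c'$ are $\tO(m^{-0.2})$, and
\[
\|\bs v^\bullet\|^2=ms^2\big(\bar e_\bullet-\bar o_\bullet^2+\tO(m^{-0.1})\big),\qquad\bullet\in\{x,h\}.
\]
\end{lemma}

\begin{proof}
Each concentration bound below fails with probability at most $n^{-10}$. Assume inductively that the list vectors have entries at most $N$ in absolute value, and that all earlier corrections have entries at most $k^{-0.1}$.

Restricted to $R$, the vectors of $\mathcal X$ form a standard Gaussian array, plus the earlier corrections, plus a constant shift in the first vector. The shift disappears after projecting orthogonally to $\bs1$. There are at most $T$ vectors, and the corrections have operator norm at most $\sqrt{T|R|}\,k^{-0.1}$. So this array has $s_{\min}\ge\sqrt{|R|}/2$. The same holds for $\mathcal Y$ on $R'$.

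It follows that the least-norm vector on $R$ (or on $B$) with prescribed scalar products of size at most $z$ against $\mathcal X$ has entries $\tO(z/|R|)$. The same holds for $\mathcal Y$ with $|R'|$. The vector $P\bs\zeta$ is of this form with $z=\tO(\sqrt m)$, which gives its bound.

We next bound the scalar products of the uncorrected message with the lists. On $B\setminus R$,
\[
v_i^\bullet=(\Delta_i^\bullet-s\bar o_\bullet\zeta_i^\bullet)+s\bar o_\bullet(P\bs\zeta)_i^\bullet,\qquad \|P\bs\zeta\|=\tO(1).
\]
Given the past, the terms in parentheses are independent, centered and sub-Gaussian at scale $s$. So their scalar product with any older list vector is $\tO(s\sqrt m)$. Given the active set, the species of $B\setminus R$ are independent with law $\PP_j$, and
\[
\EE_j\big[(\Delta^\bullet-s\bar o_\bullet\zeta^\bullet)\zeta^\bullet\big]=0,\qquad
\EE_j(\Delta^\bullet-s\bar o_\bullet\zeta^\bullet)^2=s^2(\bar e_\bullet-\bar o_\bullet^2).
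\]
The first identity gives the same bound for the scalar product with $\bs\zeta^\bullet$. The terms $s\xi_i$ also contribute $\tO(s\sqrt m)$.

Hence $\bs c$ has entries $\tO(\sqrt m/|R|)=\tO(m^{-0.2})$. For $\bs v^h$, the entries on $R$ and the residual \eqref{eq:res} contribute a further $\tO(sm^{0.7})$. So $\bs c'$ has entries $\tO(m^{0.7}/|R'|)=\tO(m^{-0.2})$. For $K_3$ large this closes the induction.

The norms follow from the second identity and Bernstein's inequality, since $R$, $R'$ and $\bs r$ contribute $\tO(s^2m^{0.9})$.
\end{proof}

\subsection{The Schur complement of a Gaussian matrix}
We use the local law of G\"otze, Naumov and Tikhomirov \cite[Theorem 4.1]{GNT} on the imaginary axis. Let $X$ be $d\times d$ with independent $\cN(0,1/d)$ entries, $|z|\le1-c$, and $C\log^2d/d\le\eta\le1$. With probability at least $1-d^{-10}$, the singular values $s_l$ of $X-z$ satisfy
\begin{equation}\label{eq:GNT}
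\Big|\frac1d\sum_l\frac{\eta}{s_l^2+\eta^2}-\gamma\Big|\le\frac{C\log^2d}{d\eta},
\qquad\text{where }\gamma>0\text{ solves }\ \gamma=\frac{\eta+\gamma}{(\eta+\gamma)^2+|z|^2}.
\end{equation}
We also need a form of the Marchenko--Pastur equation that is uniform in the weights.

\begin{lemma}\label{lem:MP}
Let $\bs g_l$ be at most $n$ independent $\cN(0,I_m/m)$ vectors, let $\tau_l\ge0$, and put
\[
\Phi(z)=z+\frac1m\sum_l\frac{\tau_lz}{1+\tau_lz}.
\]
With probability $1-n^{-10}$, the number $\bar z=m^{-1}\tr(I+\sum_l\tau_l\bs g_l\bs g_l^\top)^{-1}$ satisfies $|\bar z-z|\le|\Phi(z)-1|+C\log n/\sqrt m$ for all $z\ge0$.
\end{lemma}

\begin{proof}
Let $z_l$ be the quadratic form at $\bs g_l$ of the resolvent without its $l$-th term. The Sherman--Morrison formula gives $1=\bar z+m^{-1}\sum_l\tau_lz_l/(1+\tau_lz_l)$. These resolvents have norm at most $1$, so $|z_l-\bar z|\le C\log n/\sqrt m$ for all $l$. By monotonicity, $\bar z$ is within this distance of the root of $\Phi=1$. Finally $\Phi'\ge1$.
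\end{proof}

For a space $E$ of pairs $(\bs x,\bs h)$, let $\mathsf a_E(w)$ be $1/m$ times the trace of the form $w\|\bs x\|^2$ relative to the form $w\|\bs x\|^2+\|\bs h\|^2$.

\begin{lemma}\label{lem:schur}
Fix sets $B,D,Z$ with the typical sizes of epoch $j$, and let $\widetilde G$ have independent $\cN(0,1/n)$ entries. Let $\widetilde V=\{\bs\delta\in\RR^{B\cup D}:(\sigma\widetilde G\bs\delta)_D=\bs\delta_D\}$, identified with its image under $\bs\delta\mapsto(\bs\delta_B,(\sigma\widetilde G\bs\delta)_B)$.
\begin{enumerate}[label=(\roman*)]
\item For $\alpha'\in[\alpha,\alpha+\beta/2]$, with probability $1-n^{-5}$, $\ \mathsf a_{\widetilde V}(w(\alpha'))=\alpha'+\tO(m^{-1/2})$.
\item If $j\ge j_0$, then with probability $1-O(\log^{-2}n)$, for all $\bs\delta\in\widetilde V$ and $i\in D\cup Z$,
\[
(\sigma\widetilde G\bs\delta)_i^2\le C\log^5n\,\big(\|\bs\delta_B\|^2+\|(\sigma\widetilde G\bs\delta)_B\|^2\big).
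\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We drop the primes and the hat, and write $\fm=m/n$. Let $K=I-\sigma\widetilde G_{DD}$, with singular values $s_l$. On $\widetilde V$,
\[
\|\bs\delta\|^2=\bs\delta_B^\top M\bs\delta_B,\qquad M=I+\sigma^2\widetilde G_{DB}^\top(KK^\top)^{-1}\widetilde G_{DB}.
\]
Given the rows in $D$, the map $\bs\delta_B\mapsto(\sigma\widetilde G\bs\delta)_B$ is distributed as $\Xi=\sigma n^{-1/2}\Gamma M^{1/2}$, with $\Gamma$ standard Gaussian. Also $\mathsf a_{\widetilde V}(w)=m^{-1}\tr(I+\Xi\Xi^\top/w)^{-1}$.

Apply Lemma \ref{lem:MP} at $z=\alpha$, with the eigenvalues of $\sigma^2\fm M/w$ as weights. It then suffices to prove
\[
\frac1m\tr(I+w_1M)^{-1}=\alpha+\tO(m^{-1/2}),\qquad w_1=\frac{\sigma^2\fm\alpha}{w}.
\]
Apply the lemma again, conditionally on $K$, at $z=(1+w_1)\alpha$ with weights $w_1\sigma^2\fm/((1+w_1)s_l^2)$. Put $\eta=\sigma^2\fm\beta/\lambda$. Then $\tau_lz=\eta^2/s_l^2$ and $w_1\alpha=\beta\eta/\lambda$. It remains to show
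\begin{equation}\label{eq:target}
\frac1m\sum_l\frac{\eta^2}{s_l^2+\eta^2}=\frac\beta\lambda(\lambda-\eta)+\tO(m^{-1/2}).
\end{equation}
By \eqref{eq:w}, $\lambda-\eta=\vartheta^2\lambda/(1+\lambda^2)$ with $\vartheta^2=\sigma^2d/n$. If $d=0$, then \eqref{eq:target} is trivial.

Otherwise $\vartheta\ge1+c$ and $\eta\asymp m/n\ge k/n$. The matrix $-K/\vartheta$ has the law of $X-1/\vartheta$. With $\eta/\vartheta$ in place of $\eta$, the equation in \eqref{eq:GNT} is solved by $\gamma=(\lambda-\eta)/\vartheta$. So the left side of \eqref{eq:target} equals $\eta(\lambda-\eta)/(\sigma^2\fm)+O(\log^2n/m)$, as required.

(ii) Here $w=w(\alpha)\asymp1$. Let $U$ be the covariance in $\RR^{B\cup D}$ of a standard Gaussian vector of $\widetilde V$ for the norm with weight $w$. The squared norm of a functional on $\widetilde V$ is its variance under $U$.

For $i\in B$, let $U^{(i)}\succeq U$ be the covariance obtained when row $i$ is omitted from the norm, and put $z_i=\sigma^2\widetilde G_{i,\cdot}U^{(i)}\widetilde G_{i,\cdot}^\top$. The Sherman--Morrison formula and (i) give
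\[
\sum_{i\in B}\frac1{1+z_i}=m\,\mathsf a_{\widetilde V}(w)\ge cm .
\]
So $z_i\le C$ for at least $cm$ indices. On the other hand, $U^{(i)}$ is independent of row $i$, so the small-ball bound for Gaussian quadratic forms gives $\PP(z_i\le\epsilon\tr U^{(i)}/n)\le C\sqrt\epsilon$. By Markov's inequality, $\tr U\le n\log^4n$ with probability $1-O(\log^{-2}n)$.

For $i\in Z$, row $i$ is independent of $U$, so the variance of $(\sigma\widetilde G\bs\delta)_i$ is at most $C\log n\,\tr U/n$ with probability $1-n^{-10}$. For $i\in D$ this variance is $U_{ii}$. The law of $U$ is invariant under rotations of $\RR^D$, so $U_{ii}\le C\log n\,\tr U/d$ with the same probability. Since $d\ge cn$, this proves (ii).
\end{proof}

\subsection{Success of the linear steps}

\begin{proposition}\label{prop:linear}
W.h.p.\ all linear steps succeed. Moreover, w.h.p., for every species $i$ that leaves $B$ at time $t_j$, the sum of all later values $(\sigma G\bs\delta)_i$ is at most $y_j\log^6n$ in absolute value.
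\end{proposition}

\begin{proof}
\emph{Stage (a).} For $j<j_0$ we may take $Q=I$. For $j\ge j_0$, take the matrix $\widetilde G$ of Lemma \ref{lem:cond}(iii) at the start of the epoch. Suppose the conclusion of Lemma \ref{lem:schur}(ii) holds for it. Then, at every step of the epoch, the orthogonal projection onto $V\cap\ker(G-\widetilde G)$ is an admissible $Q$. The total failure probability is $O(J/\log^2n)=o(1)$.

\emph{The angles.} Now take $\widetilde G$ at the current step. Consider the vectors of $V'$ with $G\bs\delta=\widetilde G\bs\delta$ and $(G\bs\delta)_{R'}=0$. They form a subspace of codimension $\tO(m^{0.9})$ in both $V'$ and $\widetilde V$, on which the two norms agree. By Lemma \ref{lem:schur}(i),
\begin{equation}\label{eq:aV}
\mathsf a_{V'}(w(\alpha'))=\alpha'+\tO(m^{-0.1})\qquad\text{for }\alpha'\in\{\alpha,\ \alpha+m^{-0.05}\}.
\end{equation}
Write $\{\cdot\}$ for $m^{-1}\sum_l$. Then $\{\cos^2\theta\}=\alpha+\tO(m^{-0.1})$, and for small $\epsilon$
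\[
\mathsf a_{V'}((1+\epsilon)w)=\Big\{\frac{(1+\epsilon)\cos^2\theta}{1+\epsilon\cos^2\theta}\Big\}=\{\cos^2\theta\}+\epsilon\{\cos^2\theta\sin^2\theta\}+O(\epsilon^2).
\]
By \eqref{eq:w}, $\hat\lambda$ is decreasing in $\alpha'$ and $\hat\lambda^2/\beta'$ is nondecreasing. Therefore
\[
\frac{1+\beta'}{\alpha'\beta'}\le\frac{d\log w}{d\alpha'}\le\frac2{\alpha'\beta'}.
\]
With \eqref{eq:aV}, this gives $\{\cos^2\theta\sin^2\theta\}\le\alpha\beta/(1+\beta)+\tO(m^{-0.05})$. Hence $\{(\cos^2\theta-\alpha)^2\}\ge\alpha\beta^2/3$, and so
\begin{equation}\label{eq:spread}
\{(\cos^2\theta-\alpha)_+\}\ge c\eps^2 .
\end{equation}

\emph{Stage (c).} Condition on $\cF$, the past outer values, the angles, and the outer values of the basis vectors $\bs\delta^l$. By Lemma \ref{lem:cond}(ii) and equivariance, $(\bs e_l^x)$ and $(\bs e_l^h)$ are independent uniform frames orthogonal to the lists. Since $P\bs v=0$, the families $(\phi^x_l)$ and $(\phi^h_l)$ can be written as independent standard Gaussian families, each multiplied by a factor $1+\tO(m^{-0.1})$.

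The equations \eqref{eq:step} are
\[
\iota(\bs\delta)^\bullet\cdot\bs v^\bullet=\|\bs v^\bullet\|^2,\qquad\|\iota(\bs\delta)^\bullet\|^2=\|\bs v^\bullet\|^2+\rho_\bullet^2 .
\]
By Lemma \ref{lem:mess}, \eqref{eq:design} and \eqref{eq:lhat}, the four quantities
\[
w\|\bs v^x\|^2,\qquad\|\bs v^h\|^2,\qquad w(\|\bs v^x\|^2+\rho_x^2),\qquad\|\bs v^h\|^2+\rho_h^2,
\]
divided by $m\varkappa^2$, are close to $(1-\eps^2)\alpha^2$, $(1-\eps^2)\beta^2$, $\alpha$ and $\beta$ respectively. We now apply Bernstein's inequality to the quadratic sums in $(\phi,\xi)$. After normalization, the four equations become
\begin{gather*}
a_1=\sqrt{1-\eps^2},\qquad a_2=\sqrt{1-\eps^2},\\
\Big\{\big(a_1^2\cos^2\theta+a_2^2\sin^2\theta+a_3^2\mathbf 1_{\cos^2\theta>\alpha}+a_4^2\mathbf 1_{\cos^2\theta\le\alpha}\big)\,(\cos^2\theta,\sin^2\theta)\Big\}=(\alpha,\beta),
\end{gather*}
up to polynomials of degree at most two whose coefficients are $O(\eps^{-C}N^{-1/2})+\tO(m^{-0.1})$.

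The point $a^*$ solves this system up to $\tO(m^{-0.1})$. The Jacobian at $a^*$ is block triangular, with determinant
\[
4\eps^2\{(\cos^2\theta-\alpha)_+\}+\tO(m^{-0.1})\ge c\eps^4
\]
by \eqref{eq:spread}. For $K_2$ and then $K_3$ large, the contraction mapping theorem gives an exact solution within distance $\eps$ of $a^*$.

\emph{Outer values.} For $j\ge j_0$ we have $\varkappa\le Cs$, and $\sum_l(\sigma G\bs\delta^l)_i^2\le2\log^6n$ for $i\in D\cup Z$. So $(\sigma G\bs\delta)_i$ is a combination, with bounded coefficients, of four Gaussian variables of variance $O(s^2\log^6n)$. W.h.p., $|(\sigma G\bs\delta)_i|\le s\log^5n$ for all such $i$ and all steps.

Changing the sign of $(\phi^x,\phi^h,\xi)$ preserves their conditional law and the four equations, and it changes the sign of the outer values. These values are therefore conditionally symmetric given the past. Truncate them at $s\log^5n$ and apply Azuma's inequality. The lengths $s^2$ of the intervals after $t_j$ add up to at most $y_j^2$, which gives the last claim.
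\end{proof}

\subsection{End of the proof of Proposition \ref{prop:pass}}
Within an epoch, \eqref{eq:step} telescopes:
\[
\sum\iota(\bs\delta)=\sum(\bs v+\bs g)-\bs g_{\rm first}-\bs v_{\rm last}.
\]
The last two vectors have entries $\tO(e^{-L})$. Call $\bs x^0+\sum\bs\delta$ and $\bs h^0+\sum\sigma G\bs\delta$ the current abundance and field. By \eqref{eq:v} and the definition of $\bs r$, the following holds at each $t_j$, $j\ge1$, up to $\tO(e^{-L})$. For an ordinary species in $B$, the abundance and field equal the values $(x_{t_j},h_{t_j})$ of its process. On $R$, the field equals the abundance. On $R\cup F$, the abundance is $L+O(\log n)$.

(i) Suppose an ordinary species settles at $t_j$. Then $|h_{t_j}|>Ly_j$, so by \eqref{eq:fest} its abundance equals the positive part of its field up to $\tO(e^{-L})$. Later steps preserve the difference between field and abundance on $D$, and the abundance on $Z$. By Proposition \ref{prop:linear} they move the field by less than $Ly_j/2$. So the field keeps its sign, with a margin $y_J\ge n^{-C}$. The same applies to the species cut from $R$. Since $\fm_J\le n^{-2}$, w.h.p.\ every ordinary species has settled by $t_J$. This proves (i), with $S_0=D\cup R$.

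(ii) For each ordinary species, the output is within $1/L$ of the final value $(h_1)_+$ of its process, and it is positive exactly when that value is. The processes are independent, and each agrees with \eqref{eq:SDE} with probability $1-O(\eps\log n)$. There are $O(n^{0.7})$ other species, with abundances at most $2L$. This gives (ii).

(iii) The set $S_0$ is $\cF$-measurable. By Lemma \ref{lem:cond}(iii) and \eqref{eq:SST}, w.h.p.\ the matrix $K=(I-\sigma A)_{S_0,S_0}$ has at most $2T$ singular values below $n^{-2}$. Let $\Pi$ project onto the corresponding left singular vectors. The pass uses the columns in $H$ only through their sum. So the restriction $A'$ of $A_{S_0,H}$ to $\bs1^\perp$ is still Gaussian given the whole pass. It has $k-1\gg T$ columns, so w.h.p.\ $\|\bs z^\top A'\|\ge n^{-1/2}\|\bs z\|$ on the range of $\Pi$.

Let $\bs z$ be a unit vector. If $\|\bs z-\Pi\bs z\|\ge1/n$, then $\|\bs z^\top K\|\ge n^{-3}$. Otherwise $\|\bs z^\top A'\|\ge n^{-1/2}/2-3/n$. This proves (iii).

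(iv) Let $\omega_i$ be the value at time $t_1=3/4$ of the $h$-coordinate of the private Brownian motion of species $i$, multiplied by $\mathbf 1_{U_i>1-\eps^2}$. For non-ordinary species take independent copies. Since $\kappa_h\le1-\eps^2$, the third inequality of Proposition \ref{prop:gain} gives $\EE[x_1\omega]\ge c\eps^2$. We conclude by the law of large numbers, since replacing the processes by the output changes the scalar product by at most $\|\bs\omega\|_1/L+\tO(n^{0.7})=o(\eps^2n)$. \qed

\section{Proof of Theorem \ref{th:main}}\label{sec:end}

The algorithm runs $\lceil e^{k^9}\rceil$ independent passes. For each, it solves the linear system $(I-\sigma A)_{S,S}\,\bs x_S=u\bs1$ on the support $S$ of the output. It accepts the result if it satisfies \eqref{eq:hom}, and if a numerical test confirms the bounds of Proposition \ref{prop:pass}(ii) with $2/\log n$ in place of $1/\log n$.

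Suppose $\bs x$ is accepted. Our triple is within $o(1)$ of a solution of \eqref{eq:sys}, and the law of $h_1$ depends continuously on the triple and has no atoms (Appendix \ref{app:sys}). Since $\mu>\mu_0(\sigma)$, the number $u+\mu\langle\bs x\rangle$ is positive and bounded away from $0$. Then
\[
\bs x^\star=\frac{\bs x}{u+\mu\langle\bs x\rangle}\qquad\text{satisfies}\qquad \bs1+\Sigma\bs x^\star=\frac{\sigma A\bs x+u\bs1}{u+\mu\langle\bs x\rangle}.
\]
So $\bs x^\star$ solves \eqref{eq:LCP} and has the stated statistics. It remains to show that w.h.p.\ some pass is accepted.

\subsection{The law of a pass given the visible rows}
Put $Y=F\cup H$ and condition on the rows of $A$ outside $Y$. Call a pass \emph{good} if it satisfies (i)--(iv). W.h.p.\ these rows form a matrix of norm at most $3$, and the conditional probability of a good pass is at least $1/2$. We work on this event.

Consider a good pass. By (i) and (iii), there is a vector $\bs x'$ supported on $S$, within $e^{-L/3}$ of $\bs x$, that satisfies the equations indexed by $S_0$ exactly. Take the nearest one. Let $\mathcal T\subset\RR^S$ be the kernel of $(I-\sigma A)_{S_0,S}$, which has dimension $2k$. Since $(I-\sigma A)_{S_0,S}\,\bs x'=u\bs1$ and $|u|\ge c$,
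\begin{equation}\label{eq:angle}
\operatorname{dist}(\bs x',\mathcal T)\ge c\sqrt n,\qquad\|\bs x'\|\le C\sqrt n .
\end{equation}

Let $\mathsf P$ be the conditional law of $\bs y=\bs x'/\sqrt n$, restricted to good passes. Its total mass is at least $1/2$, and it is spread out:
\begin{equation}\label{eq:small}
\mathsf P(\text{any ball of radius }\eps^3)\le e^{-c\eps^4n}.
\end{equation}
Indeed, the center $\bs z$ of a ball with positive mass has $\|\bs z\|\le C$. If $\bs y$ lies in this ball, (iv) forces $\bs z\cdot\bs\omega\ge c\eps^2\sqrt n$, and $\bs\omega$ is sub-Gaussian.

\subsection{Extracting almost orthogonal outputs}
Choose a closed ball $\mathcal B$, with center $\bs z$ and radius $r$, that maximizes $k^{-8}\log\mathsf P(\mathcal B)-r^2$ up to an error $k^{-8}$. Comparison with a ball that contains the whole support gives $r\le C$ and $\mathsf P(\mathcal B)\ge e^{-Ck^8}$. By \eqref{eq:small}, $r\ge\eps^3$.

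By near-maximality, every ball of squared radius $r^2-k^{-4}$ has mass at most $e^{1-k^4}\mathsf P(\mathcal B)$. For each unit vector $\bs e$, the cap $\{\bs y\in\mathcal B:(\bs y-\bs z)\cdot\bs e\ge k^{-2}\}$ lies in such a ball, centered at $\bs z+k^{-2}\bs e$.

Let $\bs y^\perp$ be the component of $\bs y$ orthogonal to $\bs z$. Remove from $\mathcal B$ the concentric ball of squared radius $r^2-k^{-4}$ and, if $\bs z\ne0$, the two caps in the directions $\pm\bs z$. Let $\mathsf P'$ be $\mathsf P$ conditioned on what remains. Then $\eps^6/2\le\|\bs y^\perp\|^2\le C$ under $\mathsf P'$. For two independent samples, the cap bound gives
\begin{equation}\label{eq:orth}
\frac{|\bs y_1^\perp\cdot\bs y_2^\perp|}{\|\bs y_1^\perp\|\,\|\bs y_2^\perp\|}\le2k^{-2}\eps^{-3}\qquad\text{outside a set of mass }Ce^{-k^4}.
\end{equation}

\subsection{The hidden rows}
The matrix $\Gamma=\sqrt nA_{Y,\cdot}$ is standard Gaussian and independent of $\mathsf P'$. The equations indexed by $Y$ read $\Gamma\bs y=\bs b(\bs y)$, where $\bs b(\bs y)=(\bs x'_Y-u\bs1)/\sigma$ has entries $O(L)$. Let
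\[
E_{\bs y}=\{\|\Gamma\bs y-\bs b(\bs y)\|_\infty\le e^{-2k^2}\},\qquad \mathsf v=(2e^{-2k^2})^{2k},
\]
so that $\mathsf v$ is the volume of this box.

Condition on $\Gamma\bs z$, on the event $\Omega=\{\|\Gamma\bs z\|_\infty\le L\|\bs z\|\}$, which holds w.h.p. Then $\Gamma\bs y$ has independent Gaussian entries with means $O(L)$ and variance $\|\bs y^\perp\|^2$. For $K_3$ large,
\[
p(\bs y):=\PP(E_{\bs y}\mid\Gamma\bs z)\ge\mathsf v\,e^{-CkL^2\eps^{-6}}\ge\mathsf v\,e^{-k^{3/2}}\ge e^{-5k^3}.
\]
For a pair that satisfies the inequality in \eqref{eq:orth}, the joint density of $(\Gamma\bs y_1,\Gamma\bs y_2)$ on the two boxes is the product of the marginal densities times
\[
\exp\big(O(k\cdot k^{-2}\eps^{-3}\cdot L^2\eps^{-6})\big)=1+o(1).
\]
Thus $X=\int\mathbf 1_{E_{\bs y}}\,p(\bs y)^{-1}\,\mathsf P'(d\bs y)$ has conditional mean $1$ and conditional second moment at most $1+o(1)+Ce^{-k^4+5k^3}$. So $X\to1$ in probability.

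Let $E'_{\bs y}$ be the event that the $2k\times2k$ matrix $(I-\sigma A)_{Y,\cdot}|_{\mathcal T}$ has $s_{\min}\le e^{-k^2}$. Given $\Gamma\bs y$, the rows of $\Gamma|_{\mathcal T}$ are independent Gaussian vectors with a common covariance, which is at least $cI$ by \eqref{eq:angle}. So \eqref{eq:SST} gives $\PP(E'_{\bs y}\mid\Gamma\bs y)\le Cne^{-k^2}$. Also $\PP(E_{\bs y})\le\mathsf v\,C^k$, because $\|\bs y\|\ge c$. Therefore
\[
\EE\Big[\mathbf 1_\Omega\int\mathbf 1_{E_{\bs y}\cap E'_{\bs y}}\,p(\bs y)^{-1}\,\mathsf P'(d\bs y)\Big]\le n\,C^k\,e^{k^{3/2}-k^2}\longrightarrow0 .
\]
It follows that, w.h.p., the set of $\bs y$ for which $E_{\bs y}$ holds and $E'_{\bs y}$ fails has $\mathsf P'$-mass at least $e^{-5k^3}/2$. Its $\mathsf P$-mass is then at least $e^{-Ck^8}$.

For such a $\bs y$, adding to $\bs x'$ a vector of $\mathcal T$ of norm at most $C\sqrt k\,e^{-k^2}$ solves the equations indexed by $Y$. This correction is much smaller than the margins $n^{-C}$ in (i), so all sign conditions are preserved. The corrected vector solves \eqref{eq:hom}. It is the unique solution of the linear system on $S$, so the pass is accepted.

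Given $A$, the passes are independent. Hence one of the $\lceil e^{k^9}\rceil$ passes is accepted w.h.p.

\subsection{Running time}
A pass has at most $T$ steps. Each consists of linear algebra, four equations of degree at most two in four unknowns, and a semidefinite program whose constraints hold with room to spare. By \eqref{eq:SST} and a union bound, w.h.p.\ all principal submatrices of $I-\sigma A$ have $s_{\min}\ge4^{-n}$. The data of these programs then have size $e^{O(n)}$, and the ellipsoid method solves them in polynomial time.

The remaining computations concern a single species and do not involve $A$. The triple of Lemma \ref{lem:approx} is found by a search among $\exp(\eps^{-C})$ candidates (Appendix \ref{app:sys}). The functions $f$ and $\psi$, the expectations of Section \ref{sec:one} and the paths of \eqref{eq:xh} can be computed to precision $e^{-k}$ in time $e^{O(k)}$, by finite differences, sampling and the Euler scheme. The law $\PP_j$ is sampled by rejection, since $\fm_j\ge n^{-C}$.

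These rounding errors are harmless. Lemma \ref{lem:cond} holds whatever the messages are, and the errors are far below every tolerance used above. By (M1), w.h.p.\ they change no settling decision in a given pass. The total time is $e^{O(k^9)}=\exp((\log n)^C)$. \qed

\appendix

\section{Proofs of Lemmas \ref{lem:sys} and \ref{lem:approx}}\label{app:sys}

Throughout, $\tau=1-t$, $a=(1+\Lambda f'^2)^{-1}$, $f_0=f(0,\cdot)$, and $\xi$ is a standard Gaussian variable.

\subsection*{Estimates on $f$}
The bounds \eqref{eq:fest} hold uniformly over all continuous $\Lambda$ with values in $[0,\sigma^2]$. Indeed, $f'$ solves the uniformly parabolic equation $\partial_\tau f'=\frac12(af'')'$ with initial value $\mathbf 1_{h>0}$. The maximum principle gives $0<f'<1$ and $f''\ge0$. The derivative bounds follow by scaling from the De Giorgi--Nash estimate and the interior Schauder estimates, which need no regularity in time \cite{Lie96,Lie92}.

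Since $a\le1$, comparison with the heat equation gives the bound on $f-h_+$. Consequently $f''$ has mass at least $1/2$ on $[-C\sqrt\tau,C\sqrt\tau]$. Harnack's inequality for the linear equation $\partial_\tau f''=\frac12(af'')''$ then gives the lower bound on $f''$.

\subsection*{The slope process}
It\^o's formula gives
\[
dp_t=\Lambda\,p_t\,a^2f''^2\,dt+\sqrt a\,f''\,dW_t .
\]
So $\frac d{dt}\EE p_t^2\ge c\,\EE f''^2\ge0$. By \eqref{eq:fest} and interpolation, $f''\le C$ for $|h|\ge\tau^{1/4}$. With (M1), this gives $\EE f''^2\le C\tau^{c-1}$. Put
\[
\Theta(t,\ell)=\sigma^2\,\EE\frac{p_t^2}{1+\ell p_t^2},\qquad\ell\in[0,\sigma^2].
\]
Then $|\partial_t\Theta|\le C\tau^{c-1}$ and $\Theta(t,\sigma^2)<1$. If $\sigma^2\EE p_0^2\ge1/2$, we also have $\partial_\ell\Theta\le-c$. In that case the function $\widehat\Lambda(t)=\min\{\ell\ge0:\Theta(t,\ell)\le1\}$ belongs to
\[
\mathcal K=\{\Lambda:\ 0\le\Lambda\le\sigma^2,\ |\dot\Lambda|\le C_1\tau^{c-1}\},
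\]
where $C_1$ depends only on $\sigma$. This set is convex and compact in $C[0,1]$.

\subsection*{Continuity}
Let two triples in a compact subset of $\mathcal K\times(0,\infty)\times\RR$ be at distance $\epsilon$. Since $f''\le C\tau^{-1/2}$, the comparison principle shows that the two functions $f$ differ by at most $C\epsilon\sqrt\tau$. By interpolation, their derivatives differ by at most $C\sqrt\epsilon$. Gronwall's lemma bounds the mean squared distance between the two diffusions at time $t$ by $C\epsilon\tau^{-C}$.

Near $t=1$ we use instead $\EE(h_1-h_t)^2\le\tau$ and the bound on $\partial_t\Theta$. It follows that $\Theta$, $\widehat\Lambda$ and $\mathcal L(h_1)$ (in $\mathcal W_2$) are H\"older continuous functions of the triple. By (M1), $h_1$ has no atoms, so $\PP(h_1>0)$ is continuous too.

\subsection*{Existence}
Let $\sigma>\sqrt2$ and let $\epsilon\ge0$ be small. Given $\Lambda$ and $q$, there is a unique $u$ with $\sigma^2\EE p_0^2=1-\epsilon$, because $f_0'$ increases from $0$ to $1$. Put $\hat q=\sigma^2\EE f_0(h_0)^2$.

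As $q\to0$, $u$ stays bounded and $\hat q\ge c$. As $q\to\infty$, \eqref{eq:fest} shows that $u/\sqrt q\to z$, where $\PP(\xi<z)=(1-\epsilon)/\sigma^2<1/2$. So $z<0$, and
\[
\hat q/q\ \longrightarrow\ \sigma^2\EE(z+\xi)_+^2=1-\epsilon+\sigma^2z\,\EE(z+\xi)_+\le1-c .
\]
These limits are uniform in $\Lambda$ and $\epsilon$. Hence there are $q_-<q_+$ with $\hat q>q$ for $q\le q_-$ and $\hat q<q$ for $q\ge q_+$.

Apply Schauder's theorem on $\mathcal K\times[q_-,q_+]$ to the map that sends $(\Lambda,q)$ to $\widehat\Lambda$ and the projection of $\hat q$ onto $[q_-,q_+]$. A fixed point cannot have $q=q_\pm$, so it satisfies \eqref{eq:sysa}. Since $\EE p_t^2$ is nondecreasing, it also satisfies $\Theta(t,\Lambda(t))\in[1-\epsilon,1]$.

For $\epsilon=0$ this is a solution of \eqref{eq:sys}. Every solution has $\Lambda=\widehat\Lambda\in\mathcal K$ and $q\in[q_-,q_+]$, so the solutions form a compact set.

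For $\epsilon=\eps^2$ we obtain the triple of Lemma \ref{lem:approx}. By H\"older continuity, a triple with the same tolerances can be found in a net of $\mathcal K\times[q_-,q_+]$ of mesh $\eps^{C}$, with $u$ determined by \eqref{eq:sysa}. Such a net has $\exp(\eps^{-C})$ points. By compactness and continuity, these triples approach the set of solutions as $n\to\infty$.

\subsection*{Properties of the solutions}
By \eqref{eq:fest}, $\EE f''^2\ge c$ on $[0,3/4]$. So $\Theta(t,0)\ge1+c$ for $t\ge3/4$, and therefore $\Lambda\ge c$ there, for exact and approximate solutions alike. Letting $t\to1$ in \eqref{eq:sysc} gives $\sigma^2\PP(h_1>0)=1+\Lambda(1)$.

For an exact solution, the martingale $x_t=f(t,h_t)$ satisfies $x_1h_1=x_1^2$. Gaussian integration by parts gives $\EE x_0h_0=u\,\EE x_0+q\,\EE p_0$, while \eqref{eq:sysa} and \eqref{eq:sysb} give $\EE x_0^2=q\,\EE p_0^2$. Comparing $\EE x_1h_1$ with $\EE x_1^2$, we get
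\[
-u\,\EE(h_1)_+=q\,\EE[p_0(1-p_0)]+\int_0^1\EE[a\,p_t(1-p_t)]\,dt>0 .
\]
So $u<0$. Compactness gives $u\le-c$ and $\mu_0(\sigma)<\infty$.

\subsection*{The threshold}
Consider a solution for an arbitrary $\sigma>0$. Let $Y,Y'$ be independent with density $f_0''$, and put $z=(Y-u)/\sqrt q$ and $z'=(Y'-u)/\sqrt q$. With $h_0=u+\sqrt q\,\xi$, we have $f_0(h_0)=\sqrt q\,\EE[(\xi-z)_+\mid\xi]$ and $p_0=\PP(z<\xi\mid\xi)$. Since $(\xi-z)_+(\xi-z')_+\ge(\xi-z\vee z')_+^2$, equations \eqref{eq:sysa} and \eqref{eq:sysb} give
\[
\frac1{\sigma^2}=2\,\EE p_0^2-\frac{\EE f_0(h_0)^2}q\le\EE\,g(z\vee z'),\qquad g(y)=2\,\PP(\xi>y)-\EE(\xi-y)_+^2 .
\]
Now $g'(y)=-2y\,\PP(\xi>y)$, so $g$ attains its maximum $1/2$ only at $y=0$. As $z$ has a density, $\sigma^2>2$.

As $\sigma\downarrow\sqrt2$, the same inequality forces $z\to0$ in probability. The densities $f_0''$ are uniformly bounded and tight, so $q\to\infty$ and $u/\sqrt q\to0$. Since $\EE(h_1)_+\ge\EE(h_0)_+\ge c\sqrt q$, we conclude that $\mu_0(\sigma)\to0$. \qed

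\end{document}
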